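\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\go}{\mathfrak o}
\newcommand{\gp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Weight aspect bounds for cohomological automorphic representations of $GL_3/\Q$, uniformly in the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

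\begin{abstract}
We show that $GL_3/\Q$ has at most $e^{CN^4}\lambda^2$ cohomological cuspidal automorphic representations of weight $\lambda$ and level $N$, where $C$ is absolute. Marshall's bound was $\lambda^{3-4/27+\epsilon}$, with an unspecified dependence on the level. The method applies to every $GL_d$ with $d \ge 3$, and gives the exact order of growth for a family of weights on $GL_4$.
\end{abstract}

\maketitle

\section{Introduction}

In this article we bound the number of cohomological cuspidal automorphic representations of large weight on $GL_3/\Q$, saving a full power of the weight and allowing the level to vary. Let $V_\lambda$ be the irreducible algebraic representation of $GL_3$ with highest weight $(\lambda,0,-\lambda)$. Up to twist, no other coefficient system supports cuspidal cohomology \cite[Ch II, Prop 6.12]{BW}. For $N \ge 1$, let $K(N) \subset GL_3(\widehat\Z)$ be the principal congruence subgroup. We write $\cA_\lambda(N)$ for the set of cuspidal automorphic representations $\pi$ of $GL_3/\Q$ that have a nonzero $K(N)$-fixed vector and satisfy $H^*(\g, SO(3); \pi_\infty \otimes V_\lambda) \ne 0$.

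\begin{theorem}
\label{maincusp}
There is an absolute constant $C$ such that $|\cA_\lambda(N)| \le e^{CN^4} \lambda^2$ for all $N, \lambda \ge 1$.
\end{theorem}

In particular $|\cA_\lambda(N)| \le \lambda^{2+o(1)}$ whenever $N = o((\log \lambda)^{1/4})$, with no condition on the prime factors of $N$.

Theorem \ref{maincusp} comes from a bound for the cohomology of $SL_d(\Z)$. Let $\mu = \sum \mu_i \omega_i$ be a nonzero dominant weight of $SL_d$, written in terms of the fundamental weights, and let $V_\mu$ be the corresponding representation. Put $|\mu| = \sum \mu_i$, and let $\nu$ be the number of positive roots that are not orthogonal to $\mu$. Then $\dim V_\mu \asymp |\mu|^\nu$ as $\mu$ runs over the multiples of a fixed weight.

\begin{theorem}
\label{maincoh}
Let $d \ge 3$. There is a constant $C$, depending only on $d$, with the following property. If $\sigma$ is a complex representation of $SL_d(\Z)$ with finite image and dimension $\delta$, then for all $i$ and $\mu$ we have
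\begin{enumerate}[(a)]
\item $\dim H^i(SL_d(\Z), \sigma \otimes V_\mu) \le e^{C\delta} |\mu|^{\nu-1}$,
\item $\dim H^i(SL_d(\Z), \sigma \otimes V_\mu) \le C \delta |\mu|^{\nu} / \log(2|\mu|)$.
\end{enumerate}
\end{theorem}

By Shapiro's lemma, the same bounds hold for $H^i(\Gamma', V_\mu)$ when $\Gamma'$ is any subgroup of index $\delta$. Part (b) is linear in the index, and gives a saving in the range where the level is too large for (a) to be useful.

At a fixed level, the trivial bound in Theorem \ref{maincusp} is $\lambda^3$. Marshall \cite{Ma2} improved this to $\lambda^{3-4/27+\epsilon}$, which is the best bound we have found in the literature. More is known for $GL_2$ over an imaginary quadratic field, where the trivial bound in weight $k$ is $k^2$. Finis, Grunewald and Tirao \cite{FGT} obtained $k^2/\log k$ from the trace formula, Marshall \cite{Ma1} obtained $k^{5/3+\epsilon}$, Hu \cite{Hu} obtained $k^{3/2+\epsilon}$, and Fu \cite{Fu} reached the sharp bound $k$. Guerrero S\'anchez and Souza \cite{GS} have formulated a general conjecture on the growth of cohomology in the weight aspect.

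The exponent $2$ in Theorem \ref{maincusp} is the analogue for $GL_3$ of Fu's theorem. The uniformity in $N$ has no counterpart in the power savings just listed. Following Calegari and Emerton \cite{CE}, those results start from the fact that the completed homology of a given tame level is a torsion module over an Iwasawa algebra. Their constants depend on an annihilator of this module, about which one knows only that it is nonzero. In \cite{Fu} they also depend on a compactness argument, applied to a faithfulness theorem of the kind proved by Ardakov and Wadsley \cite{AW2}. Most of our work goes into replacing these two qualitative steps by estimates, and we do not use completed cohomology.

Symmetric square lifts give $|\cA_\lambda(N)| \gg \lambda$ for large even $\lambda$ \cite[Sec 3.4]{AS}, and the computations in \cite{AP} suggest that this is the true order of growth. We do not prove this, and we do not obtain a polynomial dependence on $N$. However, the exponent in Theorem \ref{maincoh}(a) cannot be lowered in general, even for cuspidal cohomology. Let $\cB_\lambda(N)$ be the analogue of $\cA_\lambda(N)$ for $GL_4/\Q$ and the highest weight $(\lambda,\lambda,-\lambda,-\lambda)$.

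\begin{cor}
\label{GL4}
For every fixed $N$ we have $|\cB_\lambda(N)| \asymp_N \lambda^3$ as $\lambda \to \infty$.
\end{cor}

\subsection{Proof of Theorem \ref{maincusp} and Corollary \ref{GL4} assuming Theorem \ref{maincoh}}

Let $Z^+$ be the group of positive real scalar matrices. The space $GL_3(\Q) \backslash GL_3(\A) / K(N) Z^+$ consists of $\varphi(N)$ copies of $\Gamma(N) \backslash SL_3(\R)$. Each $\pi \in \cA_\lambda(N)$ contributes to its cuspidal cohomology, which injects into the ordinary cohomology \cite{B}. Therefore
\[
|\cA_\lambda(N)| \le \varphi(N) \sum_i \dim H^i(\Gamma(N), V_\lambda) = \varphi(N) \sum_{i, \sigma} \dim \sigma \cdot \dim H^i(SL_3(\Z), \sigma \otimes V_\lambda),
\]
where $\sigma$ runs over the irreducible representations of $SL_3(\Z/N)$. This group has order at most $N^8$, so $\dim \sigma \le N^4$ and $\sum \dim \sigma \le N^8$. Theorem \ref{maincusp} now follows from Theorem \ref{maincoh}(a) with $|\mu| = 2\lambda$ and $\nu = 3$.

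The same argument with $d = 4$, $\mu = 2\lambda\omega_2$ and $\nu = 4$ gives the upper bound in Corollary \ref{GL4}. For the lower bound, let $s_j$ be the dimension of the space of Siegel cusp forms for $Sp_4(\Z)$ of weight $\mathrm{Sym}^j \otimes \det^3$. It is shown in \cite[Sec 2]{Pe} that
\[
\sum_j s_j x^j = \frac{x^{36}}{(1-x^6)(1-x^8)(1-x^{10})(1-x^{12})},
\]
so $s_{2\lambda} \gg \lambda^3$ for large $\lambda$. By \cite[Sec 4.2]{CR}, which uses Arthur's classification, $s_{2\lambda}$ for $\lambda > 0$ is the number of everywhere unramified symplectic cuspidal representations of $PGL_4/\Q$ with infinitesimal character $\{\pm(\lambda+\frac32), \pm(\lambda+\frac12)\}$. These lie in $\cB_\lambda(1)$ by \cite[Lemme 3.14]{Cl}.

\section{Proof of Theorem \ref{maincoh}}

Here we deduce Theorem \ref{maincoh} from Proposition \ref{kernel}, a local statement whose proof occupies Section \ref{kernels}.

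\subsection{Notation}

From now on, implied constants and the constants $C_0, C_1, C_2$ depend only on $d$. We take $p = 3$, and define
\[
G(n) = \{ g \in SL_d(\Z_p) : g \equiv 1 \ (p^n) \}, \qquad G = G(2), \qquad \Gamma = SL_d(\Z) \cap G.
\]
The group $\Gamma$ is neat. We write $h^i$ for $\dim H^i$.

We use $\cO$ for the ring of integers in a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. The valuation $v$ and the lengths of $\cO$-modules are normalized so that $v(p) = 1$ and $\cO/p$ has length $1$. If $a \in M_D(\cO[G])$ and $E$ is a $G$-module, then $a|E$ is the resulting endomorphism of $E^D$, with scalars extended if necessary.

Let $x$ be an $n \times n$ matrix over $\cO$ whose elementary divisors have valuations $v_1, \ldots, v_n \in [0,\infty]$. For an integer $s \ge 1$ we put
\[
\ell_s(x) = \sum_i \min(v_i, s), \qquad \nul_s(x) = |\{ i : v_i \ge s \}|.
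\]
Both depend only on $x$ modulo $p^s$, and neither changes when $\cO$ is enlarged. We shall need the following facts.
\begin{enumerate}[({F}1)]
\item $\dim \ker x \le \nul_s(x) \le \ell_s(x)/s$.
\item If $x$ is block triangular modulo $p^s$ with diagonal blocks $x_j$, then $\ell_s(x) \le \sum \ell_s(x_j)$. This holds because $\ell_s(x)$ is the length of the cokernel of $x$ modulo $p^s$.
\item If $x-y$ is congruent modulo $p^s$ to a matrix of rank at most $r$, then $\nul_s(x) \le \nul_s(y) + r$. This holds because $n - \nul_s(x)$ is the minimal number of generators of the image of $x$ modulo $p^s$.
\item $x$ has a square submatrix $y$ of size $n - \nul_s(x)$ with $\nul_s(y) = 0$. To find it, perform Gaussian elimination, always pivoting on an entry of least valuation.
\end{enumerate}

\subsection{Outline of proof}

The following proposition converts a bound modulo $p^s$ on a single permutation representation into bounds in characteristic zero on $V_\mu$. Its constants do not depend on $\cO$, on the size of the matrix $a$, or on the support of $a$.

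\begin{prop}
\label{kernel}
There are $C_1, C_2 \ge 4$ such that the following holds. For each $\mu$ and each integer $s \ge 2$ there is a finite $G$-set $Y$, all of whose stabilizers lie in $G(s)$, with this property: if $a \in M_D(\cO[G])$ and $B \ge D$ satisfy
\begin{equation}
\label{hyp}
\ell_s(a | \cO[Y]) \le B |Y|,
\end{equation}
then
\begin{enumerate}[(a)]
\item $\dim \ker(a|V_\mu) \le e^{C_2 s} |\mu|^{\nu-1}$, provided $s \ge C_1 B$;
\item $\dim \ker(a|V_\mu) \le C_2 B |\mu|^\nu / s$, provided $|\mu| \ge e^{C_2 s}$.
\end{enumerate}
\end{prop}

The proof of Theorem \ref{maincoh}(a) has four steps, of which the last two make up the proposition.
\begin{enumerate}[(i)]
\item The cohomology is bounded by the kernel of a combinatorial Laplacian. After twisting by $\sigma$, this is a matrix $a$ of size $D \ll \delta$.
\item The standard representation of $SL_d$ has no interior cohomology at any level, and is trivial modulo $p^s$ on $G(s)$. Together with a bound for torsion, this gives (\ref{hyp}) with $B \ll \delta$, for every $s$.
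\item When $s \ge C_1 B$, the matrix $a$ has nearly full rank modulo $p^s$ on a space of locally analytic functions. By interpolation, it has nearly full rank on polynomials modulo $p^S$, where $S = e^{O(s)}$.
\item We regard $a$ as a matrix of $p$-adic differential operators. Its rank is then an integer, so nearly full rank implies full rank. Hence $\ker a$ satisfies differential equations whose reductions have order $O(DS)$, and each such equation cuts the number of free variables from $\nu$ to $\nu-1$.
\end{enumerate}
The exponential dependence on $\delta$ arises in (iii), where we interpolate at $e^{O(s)}$ points with $s \asymp \delta$. The use of a strongly acyclic coefficient system in (ii) is suggested by the work of Bergeron and Venkatesh \cite{BV}. The idea of saving a full power by passing to a ring with commutative reduction is due to Fu \cite{Fu}, who uses the microlocalization of Ardakov and Wadsley \cite{AW1}.

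\subsection{Cohomology of the standard representation}

Let $\Sigma$ be a free $\Z$-module of finite rank on which $\Gamma$ acts through a finite quotient. Let $Y$ be a finite $G$-set whose stabilizers lie in $G(s)$, and put $E = \Sigma \otimes \Z[Y]$.

\begin{lemma}
\label{standard}
We have $h^i(\Gamma, E \otimes \C^d) \ll p^{-s} \rk E$ for all $i$.
\end{lemma}

\begin{proof}
Put $W = E \otimes \C^d$. We first show that the interior cohomology of $W$ vanishes. For this we may pass to a subgroup of finite index that acts trivially on $E$. Interior classes are represented by square integrable harmonic forms, and the space of such forms is a sum of spaces $H^i(\mathfrak{sl}_d, SO(d); \pi \otimes \C^d)$ with $\pi$ irreducible and unitary \cite{BG}. Since $d \ge 3$, the representation $\C^d$ is not isomorphic to its twist by the Cartan involution, so these spaces vanish by \cite[Ch II, Prop 6.12]{BW}.

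Thus $H^i(\Gamma, W)$ injects into the cohomology of the Borel--Serre boundary \cite{BS}. Covering the boundary by its closed faces, we obtain
\[
h^i(\Gamma, W) \ll \sum_{Q} \sum_j h^j(\Gamma \cap Q, W),
\]
where $Q$ runs over representatives for the finitely many $\Gamma$-conjugacy classes of proper rational parabolic subgroups. Let $U$ be the unipotent radical of $Q$. The center of $\Gamma \cap U$ contains an $SL_d(\Z)$-conjugate $u$ of the elementary matrix $1 + p^2 e_{1d}$, such that $(\Gamma \cap U)/\langle u \rangle$ is torsion free. This nilpotent group and the torsion free arithmetic group $(\Gamma \cap Q)/(\Gamma \cap U)$ both have finite classifying spaces. Two applications of the Hochschild--Serre spectral sequence therefore give $h^j(\Gamma \cap Q, W) \ll \dim W^u$.

Every orbit of $u$ on $Y$ has at least $p^{s-2}$ elements, and a vector in $W^u$ is determined by its components at one point of each orbit. Hence $\dim W^u \ll p^{-s} \rk E$.
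\end{proof}

\subsection{The Laplacian modulo $p^s$}

The next lemma is a form of Gabber's bound for torsion \cite{So}. The same integrality argument underlies L\"uck's approximation theorem \cite{Lu}.

\begin{lemma}
\label{torsion}
Let $x : E_1 \to E_2$ be a map between full lattices in Euclidean spaces, with operator norm at most $R \ge 1$. If the adjoint $x^*$ maps $E_2$ into $E_1$, then $|(\coker x)_{\rm tors}| \le R^{2 \rk E_1}$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $x$. The order of the torsion subgroup is the greatest common divisor of the $r \times r$ minors of $x$. It therefore divides the trace of $\wedge^r(x^*x)$, which is the product of the nonzero eigenvalues of $x^*x$.
\end{proof}

Fix a finite free resolution of $\Z$ over $\Z[\Gamma]$, with ranks $r_i$. The cohomology of any $\Gamma$-module $W$ is then computed by a complex with terms $W^{r_i}$, whose differentials are given by fixed matrices $\partial_i$ over $\Z[\Gamma]$. Fix $i$, and define
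\[
\Delta = \partial_i^* \partial_i + \partial_{i-1} \partial_{i-1}^* \in M_{r_i}(\Z[\Gamma]),
\]
where $*$ transposes a matrix and inverts group elements. Because $\Delta$ maps cocycles to coboundaries, every finite dimensional representation $W$ satisfies
\begin{equation}
\label{hodge}
h^i(\Gamma, W) \le \dim \ker(\Delta|W).
\end{equation}
Equality holds when $W$ is unitary.

\begin{lemma}
\label{modps}
With $E$ as above, we have $\log_p |\coker(\Delta | (E/p^s))| \ll \rk E$.
\end{lemma}

\begin{proof}
Put $b = h^i(\Gamma, E \otimes \C)$ and $E' = E \otimes \Z^d$. The stabilizers of points of $Y$ act trivially on $(\Z/p^s)^d$, so $E'/p^s \simeq (E/p^s)^d$ as $\Gamma$-modules. The universal coefficient theorem gives
\[
d s b \le \log_p |H^i(\Gamma, E'/p^s)| \le s \, h^i(\Gamma, E' \otimes \C) + \sum_{j = i}^{i+1} \log_p |H^j(\Gamma, E')_{\rm tors}|.
\]
Give $E \otimes \R$ a $\Gamma$-invariant inner product, and $\R^d$ the usual one. The norm of $\gamma \in \Gamma$ on $E' \otimes \R$ equals its norm on $\R^d$, and its adjoint $\gamma^{-1} \otimes \gamma^t$ preserves $E'$. Lemma \ref{torsion} thus applies to the differentials with $R \ll 1$, and shows that the torsion terms are $O(\rk E)$. With Lemma \ref{standard}, this gives $sb \ll \rk E$.

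The cokernel of $\Delta|E$ has rank $b$, and by Lemma \ref{torsion} its torsion subgroup has order $e^{O(\rk E)}$. Reducing it modulo $p^s$ proves the lemma.
\end{proof}

\subsection{Completing the proof}

Realize $\sigma$ on an $\cO_F$-lattice $\Sigma$, where $F$ is a number field, so that $\rk_\Z \Sigma = \delta [F:\Q]$. Write $\Delta = \sum_\gamma \Delta_\gamma \gamma$ with $\Delta_\gamma \in M_{r_i}(\Z)$. For each prime $\gp | p$ of $F$, a basis of the completion $\Sigma_\gp$ gives a matrix
\[
a_\gp = \sum_\gamma (\Delta_\gamma \otimes \sigma(\gamma)) \, \gamma \in M_D(\cO_{F,\gp}[G]), \qquad D = r_i \delta.
\]
Restriction to $\Gamma$ is injective on cohomology, and dimensions are unchanged by extension of scalars. Hence (\ref{hodge}) gives
\[
h^i(SL_d(\Z), \sigma \otimes V_\mu) \le \dim \ker(a_\gp | V_\mu)
\]
for every $\gp$. Let $s \ge 2$, and take $Y$ from Proposition \ref{kernel}. Lemma \ref{modps} states that
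\[
\sum_{\gp | p} [F_\gp : \Q_p] \, \ell_s(a_\gp | \cO_{F,\gp}[Y]) \ll \delta [F:\Q] |Y|.
\]
At least one $a_\gp$ therefore satisfies (\ref{hyp}) with $B = C_0 \delta$, where we take $C_0 \ge \max_i r_i$.

Part (a) of Theorem \ref{maincoh} follows on choosing $s = \lceil C_1 B \rceil$. For part (b) we choose $s = \lfloor C_2^{-1} \log |\mu| \rfloor$ if this is at least $2$. Otherwise $|\mu| \ll 1$, and the trivial bound $D \dim V_\mu$ suffices.

\section{Kernels of matrices over $\cO[G]$}
\label{kernels}

We now prove Proposition \ref{kernel}. We are free to enlarge $\cO$. We write $z = (z_1, \ldots, z_\nu)$, and let $\cO\langle z \rangle$ be the $p$-adic completion of $\cO[z]$. We let $F_M \subset \cO[z]$ be the polynomials of total degree at most $M$, and put $n(M) = \rk F_M$. Thus $n(M) = \binom{M+\nu}{\nu}$ for $M \ge 0$, and $n(M) = 0$ for $M < 0$.

\subsection{A polynomial model for $V_\mu$}

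Put $k_i = \mu_{d-i}$, and let $P$ be the block upper triangular subgroup of $SL_d$ whose blocks break at those $i$ with $k_i \ne 0$. There are $O(1)$ possibilities for $P$. The unipotent radical of the opposite parabolic has dimension $\nu$, and we write its elements as $u(z)$, using the matrix entries as coordinates. Let $m_i$ denote the upper left $i \times i$ minor.

For $g \in G$, the polynomial $m_i(g u(z))$ has degree less than $d$ and is congruent to $1$ modulo $p^2$. We may therefore define $g \cdot z$ by $g u(z) \in u(g \cdot z) P$. Each coordinate of $g \cdot z$ is, up to sign, an $i \times i$ minor of $g u(z)$ divided by $m_i(g u(z))$, for some $i$. The formulas
\begin{equation}
\label{action}
(g^{-1} f)(z) = j(g,z) f(g \cdot z), \qquad j(g,z) = \prod_i m_i(g u(z))^{k_i}
\end{equation}
define an action of $G$ on $\cO\langle z \rangle$. By the Borel--Weil theorem, the translates of the constant function $1$ span a copy of $V_\mu$ over $\cO[1/p]$. It consists of polynomials of degree at most $d|\mu|$.

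Let $\cR$ be the ring of series $\sum_{n \ge 0} p^n f_n$ with $f_n \in \Z_p[z]$ of degree at most $dn$. The polynomials $m_i(g u(z))$ lie in the multiplicative group $1 + p\cR$. Whatever the size of $\mu$, we therefore have
\begin{equation}
\label{growth}
j(g,z) \in \cR, \qquad g \cdot z = z + p^2 \phi(z),
\end{equation}
where each component of $\phi$ is the product of an element of $\cR$ and a polynomial in $\Z_p[z]$ of degree at most $d$. If $g \in G(s)$, then $j(g,z) \equiv 1$ and $g \cdot z \equiv z$ modulo $p^s$.

\subsection{Choosing the set $Y$}

Let $\go$ be the ring of integers in the unramified extension of $\Q_p$ of degree $(d+1)^\nu$, and assume that $\go \subset \cO$. The maps $z \mapsto g \cdot z$ give an action of $G$ on $X = (\go/p^{2s})^\nu$. We define $Y \subset X$ to be the set of points whose stabilizer lies in $G(s)$. It is $G$-stable because $G(s)$ is normal. The reason for using $\go$ in place of $\Z_p$ is the following lemma.

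\begin{lemma}
\label{free}
We have $|X \setminus Y| \ll |X|/s$.
\end{lemma}

\begin{proof}
For $Z \in \mathfrak{sl}_d(\Z_p)$, let $Z(z)$ be the derivative of $g \cdot z$ at $g = 1$ in the direction $Z$. This is a vector of polynomials in $\Z_p[z]$ of degree at most $d$. It is nonzero when $Z \ne 0$, because $\mathfrak{sl}_d(\Q_p)$ is simple and $P$ is proper.

Identify $\go^\nu$ with a power of $\Z_p$. For $x \in \go^\nu$, the $\Z_p$-linear map $Z \mapsto Z(x)$ has a matrix whose entries are polynomials in the coordinates of $x$. If $\tau \in \go$ generates $\go[1/p]$ over $\Q_p$, then no nonzero polynomial over $\Q_p$ of degree at most $d$ vanishes at $x = (\tau, \tau^{d+1}, \ldots, \tau^{(d+1)^{\nu-1}})$. The map is injective at this point, so some minor $\Phi(x)$ of size $d^2-1$ is not identically zero.

Now suppose that $x \in \go^\nu$ reduces to a point of $X \setminus Y$. This point is fixed by an element of $G \setminus G(s)$, and a suitable $p$-power $g$ of that element lies in $G(s) \setminus G(s+1)$. Write $g \equiv 1 + p^s Z$ modulo $p^{2s}$, with $Z \in \mathfrak{sl}_d(\Z_p)$ nonzero modulo $p$. Then $g \cdot x \equiv x + p^s Z(x)$ modulo $p^{2s}$. Hence $p^s$ divides $Z(x)$, and so it divides $\Phi(x)$. For a fixed nonzero polynomial $\Phi$, the set of such $x$ has measure $O(p^{-cs})$ for some $c > 0$.
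\end{proof}

From now on we assume that $a$ satisfies (\ref{hyp}) for this set $Y$.

\subsection{Locally analytic functions}

Choose representatives $\Xi \subset \go$ for $\go/p^{2s}$, put $q = |\Xi| = e^{O(s)}$, and identify $X$ with $\Xi^\nu$. On the polydisc around $x \in X$ we use the coordinate $t = (z-x)/p^{2s}$. Formula (\ref{action}) gives an action of $G$ on
\[
\mathcal E = \bigoplus_{x \in X} \cO\langle t \rangle,
\]
for which the restriction map $\cO\langle z \rangle \to \mathcal E$ is equivariant. The module $\mathcal E$ has a topological basis consisting of the functions $1_x t^\beta$, and we say that the index $(x,\beta)$ has degree $|\beta|$. Let $\rho(m)$ be the number of indices of degree $m$, and $\rho(I)$ the number with degree in an interval $I$. The function $\rho(m)$ is nondecreasing, and for $m \ge 1$ we have
\begin{equation}
\label{rho}
\rho([0,m)) = q^\nu n(m-1), \qquad \rho(m) = \frac{\nu}{m} \rho([0,m)).
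\end{equation}

Let $A$ be the matrix of $a$ on $\mathcal E^D$ in this basis. For a finite interval $I$, let $A_I$ be the square submatrix formed by the rows and columns with degree in $I$. We call a matrix \emph{tame} if its entries are integral, and those in a row of degree $m'$ and a column of degree $m$ have valuation at least $m'-m$. Tame matrices form a ring.

\begin{lemma}
\label{local}
The matrix $A$ is tame, and $\nul_s(A_I) \ll B \rho(I)/s$ for every finite interval $I$.
\end{lemma}

\begin{proof}
If $g$ maps $x$ to $x'$ in $X$, then
\[
g^{-1}(1_{x'} t^\beta) = 1_x \, j(g, x + p^{2s} t) \, \psi(t)^\beta, \qquad \psi(t) = p^{-2s} \big( g \cdot (x + p^{2s} t) - x' \big).
\]
Both $j$ and $\psi$ are integral series in $t$. Their coefficients of degree $n \ge 1$ are divisible by $p^{2sn}$ and $p^{2s(n-1)}$ respectively. The entries of the matrix of $g^{-1}$ therefore have valuation at least $2s(m'-m)$. It follows that $A$ is tame, and that $G$ preserves the increasing filtration of $\mathcal E/p^s$ by degree.

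The $m$th graded piece of this filtration is a sum of free $\cO/p^s$-modules of rank $\rho(m)/|X|$, indexed by $X$ and permuted by $G$. Suppose that $x \in Y$ and that $g$ fixes $x$. Then $g \in G(s)$, so $j \equiv 1$ and $\psi(t) \equiv \psi(0) + t$ modulo $p^s$. Thus $g$ acts trivially on the summand indexed by $x$. The summands indexed by $Y$ therefore form $\rho(m)/|X|$ copies of $(\cO/p^s)[Y]$. By (\ref{hyp}) and Lemma \ref{free},
\[
\ell_s(A_{\{m\}}) \le \frac{\rho(m)}{|X|} \big( B|Y| + Ds |X \setminus Y| \big) \ll B \rho(m).
\]
Now apply (F2) and (F1).
\end{proof}

We next pass to a basis of $\mathcal E$ consisting of polynomials in $z$, which is a variant of the one constructed by Amice \cite{Am}. In one variable, put
\[
\Theta(z) = \prod_{y \in \Xi} (z-y), \qquad \Lambda_x(z) = \frac{\Theta(z)}{(z-x)\Theta'(x)} \quad (x \in \Xi).
\]
The integer $\theta = 2s + v(\Theta'(x)) = \sum_{n=1}^{2s} |p^n \go / p^{2s} \go|$ is independent of $x$ and is at most $q$. On the disc $z = y + p^{2s} t$ we have
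\[
\Theta(z) = p^{2s} \Theta'(y) \, t \prod_{y' \ne y} \Big( 1 + \frac{p^{2s} t}{y-y'} \Big),
\]
and $v(y-y') < 2s$. On this disc, it follows that
\begin{equation}
\label{disc}
p^{-\theta} \Theta \in \go^\times \, t \, (1 + pt \, \go[pt]), \qquad \Lambda_y \in 1 + pt \, \go[pt], \qquad \Lambda_x \in pt \, \go[pt] \quad (x \ne y).
\end{equation}
Returning to $\nu$ variables, define
\[
e_{x,\beta} = \prod_{i=1}^\nu \Lambda_{x_i}(z_i) \big( p^{-\theta} \Theta(z_i) \big)^{\beta_i}.
\]
By (\ref{disc}), $e_{x,\beta}$ is a unit multiple of $1_x t^\beta$ plus terms of higher degree, and the terms of degree $|\beta| + n$ are divisible by $p^n$. Hence the $e_{x,\beta}$ form a topological basis of $\mathcal E$. The change of basis matrix $T$ on $\mathcal E^D$ and its inverse are both tame and triangular, with units on the diagonal. The matrix $A' = T^{-1} A T$ of $a$ in the new basis is therefore tame.

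\begin{lemma}
\label{newbasis}
If $I = [m_1, m_2)$, then $\nul_s(A'_I) \ll B \rho(I)/s + Ds \rho(m_2)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the coordinate projection onto the degrees in $I$. Modulo $p^s$, the matrix $(1-\Pi) T \Pi$ is supported on columns in the top $s$ degrees of $I$, and $\Pi T^{-1} (1-\Pi)$ is supported on rows in the bottom $s$ degrees of $I$. Hence $A'_I - (T^{-1})_I A_I T_I$ is congruent modulo $p^s$ to a matrix of rank at most $2Ds\rho(m_2)$. Since $T_I$ and $(T^{-1})_I$ are invertible over $\cO$, the result follows from Lemma \ref{local} and (F3).
\end{proof}

By repeated division, any $f \in \cO[z]$ can be written as $\sum_\beta f_\beta \prod_i \Theta(z_i)^{\beta_i}$, where $f_\beta \in \cO[z]$ has degree less than $q$ in each variable and vanishes if $q|\beta| > \deg f$. Lagrange interpolation shows that the $e_{x,\beta}$-coordinate of $f$ is $p^{\theta|\beta|} f_\beta(x)$. This gives the first two of the following properties, and the third is clear from the definition.
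\begin{enumerate}[({P}1)]
\item $F_M$ lies in the span of the $e_{x,\beta}$ with $|\beta| \le M/q$.
\item The $e_{x,\beta}$-coordinate of any element of $\cO\langle z \rangle$ is divisible by $p^{\theta|\beta|}$.
\item $p^{\theta(|\beta|+\nu)} e_{x,\beta} \in F_{q(|\beta|+\nu)}$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{kernel}(b)]
Let $m = \lfloor d|\mu|/q \rfloor + 1$. By (P1), $\ker(a|V_\mu)$ embeds in the kernel of $A'_{[0,m)}$. If $C_2$ is large enough, the assumption $|\mu| \ge e^{C_2 s}$ implies $|\mu| \ge s^2 q$. Then $m \ge s^2$ and $\rho([0,m)) \ll |\mu|^\nu$. Lemma \ref{newbasis}, (\ref{rho}) and (F1) now bound the dimension of this kernel by $O(B|\mu|^\nu/s)$.
\end{proof}

\subsection{Passage to polynomials}

For the rest of the paper we assume that $s \ge C_1 B$, so that in particular $D \le s$. In degree $m$, the integral structures on $\mathcal E$ and $\cO\langle z \rangle$ differ by a factor of about $p^{\theta m}$, which is unbounded. We get around this by choosing a minor whose rows and columns have nearly the same degrees, so that these factors almost cancel.

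\begin{lemma}
\label{minor}
If $C_1$ is large enough, there is a positive integer $S = e^{O(s)}$ such that the length $\mathcal L(M)$ of the image of $a : F_M^D \to (\cO\langle z \rangle / p^S)^D$ satisfies
\[
\limsup_{M \to \infty} \frac{\mathcal L(M)}{n(M)} > (D-1) S.
\]
\end{lemma}

\begin{proof}
Put $L = s^2$, let $J$ be large, and consider the intervals $I_j = [jL, (j+1)L - 2s)$ for $0 \le j < J$. Use (F4) to choose a square submatrix $b_{jj}$ of each $A'_{I_j}$. Let $b = (b_{ij})$ be the submatrix of $A'$ formed by all the chosen rows and columns, and let $r$ be its size. We bound the number of omitted rows of degree less than $JL$ using Lemma \ref{newbasis}, adding those in the gaps between the intervals. By (\ref{rho}), the total is
\[
\ll \frac{B}{s} \rho([0,JL)) + DsJ\rho(JL) \ll \frac{B}{s} \rho([0,JL)).
\]
If $C_1$ is large enough, we conclude that $r \ge (D - \frac14) \rho([0,JL))$.

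Multiply each block $b_{ij}$ by $p^{s(j-i)}$, which does not change the determinant. The blocks with $i < j$ become divisible by $p^s$. So do those with $i > j$, because by tameness their entries originally had valuation at least $(i-j-1)L + 2s \ge (i-j+1)s$. The new matrix is thus congruent modulo $p^s$ to the block diagonal matrix with blocks $b_{jj}$. All its elementary divisors therefore have valuation less than $s$, and so $v(\det b) \le sr$.

Let $M = q(JL + \nu)$. For each $j$, multiply the chosen basis vectors with degree in $I_j$ by $p^{\theta((j+1)L + \nu)}$, and the chosen coordinate functionals with degree in $I_j$ by $p^{-\theta jL}$. By (P3) and (P2), this produces $\cO$-linear maps
\[
\cO^r \longrightarrow F_M^D \overset{a}{\longrightarrow} \cO\langle z \rangle^D \longrightarrow \cO^r.
\]
Equally many rows and columns were chosen from each $I_j$. The determinant of the composite therefore has valuation at most $\kappa r$, where $\kappa = s + \theta(L+\nu) = e^{O(s)}$. Its image modulo $p^S$ has length at least $r(S-\kappa)$, and hence $\mathcal L(M) \ge r(S - \kappa)$.

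Take $S = 2D\kappa$. Since $\rho([0,JL))/n(M) \to 1$ as $J \to \infty$, the limit superior is at least $(D - \frac14)(S - \kappa) \ge (D - \frac34) S$.
\end{proof}

\subsection{Differential operators}

Let $\cD$ be the $p$-adic completion of the $\cO$-algebra generated by $z_1, \ldots, z_\nu$ and $\xi_1, \ldots, \xi_\nu$, where $[\xi_i, z_i] = p$ and all other pairs of generators commute. The monomials $z^\alpha \xi^\beta$ form a topological basis, and $\cD/\varpi$ is the commutative polynomial ring $\F[z,\xi]$. The ring $\cD$ acts on $\cO\langle z \rangle$ with $\xi_i = p \, \partial/\partial z_i$. By (\ref{action}), (\ref{growth}) and Taylor's formula, $g^{-1}$ acts as the element
\[
\sum_\beta \frac{p^{|\beta|}}{\beta!} \, j(g,z) \, \phi(z)^\beta \, \xi^\beta \in \cD.
\]
Since $v(p^{|\beta|}/\beta!) \ge |\beta|/2$, only terms with $|\beta| < 2S$ survive modulo $p^S$. By (\ref{growth}), these have degree at most $3dS$ in $z$. We may thus regard $a$ as an element of $M_D(\cD)$, whose entries modulo $p^S$ have total degree at most $w = 4dS$ in $z$ and $\xi$.

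\begin{lemma}
\label{injective}
If a row vector $b \in \cD^D$ is nonzero modulo $\varpi$, then $ba$ is nonzero modulo $p^S$.
\end{lemma}

\begin{proof}
Introduce variables $\eta = (\eta_1, \ldots, \eta_\nu)$. Let $\cO'$ be the discrete valuation ring obtained by localizing $\cO[\eta]$ at the prime ideal $(\varpi)$, and put $R = \cO'/p^S$. We let $\cD$ act on $R[z]$ by
\[
\xi_i = \eta_i + p \, \partial/\partial z_i.
\]
Choose $i$ such that the reduction $\overline{b}_i \in \F[z,\xi]$ is nonzero. Modulo $\varpi$, the operator $b_i$ is multiplication by the nonzero polynomial $\overline{b}_i(z,\eta)$. It follows that $b_i$ is injective on the $\varpi$-torsion of $R[z]$, and hence on $R[z]$.

Suppose that $ba \equiv 0$ modulo $p^S$. The image of $a$ in $R[z]^D$ then meets the $i$th summand trivially, so it embeds in the sum of the other $D-1$. In particular, the image of the vectors of degree at most $M$ has length at most $(D-1) S \, n(M+w)$ over $\cO'$, where length is normalized as before.

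This map is the reduction of a finite matrix over $\cO[\eta]$, and setting $\eta = 0$ gives the map in Lemma \ref{minor}. For a matrix over $\cO$ or $\cO'$, the length of the image modulo $p^S$ is $\max_{r \ge 0} (rS - u_r)$, where $u_r$ is the least valuation of an $r \times r$ minor. Setting $\eta = 0$ cannot decrease any $u_r$. Hence $\mathcal L(M) \le (D-1) S \, n(M+w)$ for all $M$, which contradicts Lemma \ref{minor}.
\end{proof}

\begin{lemma}
\label{equations}
For each $1 \le i \le D$ there is a row vector $c_i \in \cD^D$ that annihilates $\ker(a|V_\mu)$ and has the following reduction modulo $\varpi$: its $i$th entry is a nonzero polynomial $y_i \in \F[z,\xi]$ of degree $O(DS)$, and its other entries vanish.
\end{lemma}

\begin{proof}
Let $\cD_m \subset \cD/p^S$ be the span of the monomials of total degree at most $m$. It is free over $\cO/p^S$ of rank $n_m = \binom{m+2\nu}{2\nu}$. Consider the map $\cD_m^D \to \cD_{m+w}^D$ given by $b \mapsto ba$. By Lemma \ref{injective} its kernel lies in $\varpi \cD_m^D$. Its image therefore requires $D n_m$ generators, so the $\varpi$-torsion of the image has dimension $D n_m$ over $\F$.

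Take $m = 2\nu D w$. Then $n_{m+w}/n_m \le (1 + w/m)^{2\nu} \le e^{1/D}$, which implies $D n_m > (D-1) n_{m+w}$. The $\varpi$-torsion of the image must therefore meet each of the $D$ summands of $p^S \varpi^{-1} \cD_{m+w}^D$ nontrivially. Choose $b \in \cD^D$ such that $ba$ reduces to a nonzero element of the $i$th summand, and put $c_i = \varpi p^{-S} ba$.
\end{proof}

\subsection{Proof of Proposition \ref{kernel}(a)}

The last step is modelled on the uniqueness part of the Cauchy--Kowalevski theorem. After an unramified extension of $\cO$, we may choose $z_0 \in \cO^\nu$ such that all the polynomials $y_i(\overline{z}_0, \xi) \in \F[\xi]$ are nonzero. Let $o_i \ll DS$ be their orders of vanishing at $\xi = 0$.

Put $W = \ker(a|V_\mu)$ and $M = d|\mu|$. A vector $f \in W$ is determined by the jets $(\xi^\beta f)(z_0)$, and these vanish for $|\beta| > M$. Let $W^0 \subset W$ be the lattice on which all the jets are integral. Reducing the jets modulo $\varpi$ embeds $W^0/\varpi W^0$ in the dual of $(\F[\xi]/(\xi)^{M+1})^D$.

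If a row vector $c = \sum_\beta c_\beta(z) \xi^\beta \in \cD^D$ annihilates $f \in W^0$, then
\[
\sum_\beta c_\beta(z_0) \, (\xi^\beta f)(z_0) = 0.
\]
The functional attached to $f$ therefore vanishes on $\overline{c}(\overline{z}_0, \xi)$. We apply this to $c = \xi^\alpha c_i$ for all $\alpha$ and $i$, and obtain
\[
\dim W \le \sum_{i=1}^D \dim \F[\xi] \big/ \big( y_i(\overline{z}_0, \xi), (\xi)^{M+1} \big) = \sum_{i=1}^D \big( n(M) - n(M - o_i) \big) \ll D^2 S |\mu|^{\nu-1}.
\]
Since $D \le s$ and $S = e^{O(s)}$, this proves Proposition \ref{kernel}. \qed

\begin{thebibliography}{AW2}

\bibitem[Am]{Am} Y. Amice, \emph{Interpolation $p$-adique}, Bull. Soc. Math. France 92 (1964).

\bibitem[AW1]{AW1} K. Ardakov, S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).

\bibitem[AW2]{AW2} K. Ardakov, S. Wadsley, \emph{Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. 7 (2014).

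\bibitem[AP]{AP} A. Ash, D. Pollack, \emph{Everywhere unramified automorphic cohomology for $SL_3(\Z)$}, Int. J. Number Theory 4 (2008).

\bibitem[AS]{AS} A. Ash, G. Stevens, \emph{Cohomology of arithmetic groups and congruences between systems of Hecke eigenvalues}, J. Reine Angew. Math. 365 (1986).

\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem[B]{B} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem[BG]{BG} A. Borel, H. Garland, \emph{Laplacian and the discrete spectrum of an arithmetic group}, Amer. J. Math. 105 (1983).

\bibitem[BS]{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

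\bibitem[CE]{CE} F. Calegari, M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CR]{CR} G. Chenevier, D. Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem. Amer. Math. Soc. 237 (2015); arXiv:1207.0724.

\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[FGT]{FGT} T. Finis, F. Grunewald, P. Tirao, \emph{The cohomology of lattices in $SL(2,\C)$}, Experiment. Math. 19 (2010).

\bibitem[Fu]{Fu} W. Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024); arXiv:2201.11190.

\bibitem[GS]{GS} L. Guerrero S\'anchez, H. Souza, \emph{Asymptotics of rational representations for algebraic groups}, arXiv:2405.17360.

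\bibitem[Hu]{Hu} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on $GL_2$ and mod $p$ representations of $GL_2(\Q_p)$}, J. Eur. Math. Soc. 23 (2021).

\bibitem[Lu]{Lu} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[Ma1]{Ma1} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $GL_2$}, Ann. of Math. 175 (2012).

\bibitem[Ma2]{Ma2} S. Marshall, \emph{Bounds for the number of cohomological automorphic representations of $GL_3/\Q$ in the weight aspect}, arXiv:1812.03134.

\bibitem[Pe]{Pe} D. Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015); arXiv:1310.2508.

\bibitem[So]{So} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. 517 (1999).

\end{thebibliography}

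\end{document}
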